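\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\Lie}{\mathcal L}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The static $n$-body problem]{Quasi-local force in general relativity and the static $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that widely separated bodies cannot be in static equilibrium in general relativity. If the matter and the horizons of a static asymptotically flat spacetime with positive semidefinite Ricci tensor consist of $n$ pieces of diameter at most $L$, then all pieces lie within distance $\Lambda L$ of each other, where $\Lambda$ depends only on $n$. We also show that Newton's obstruction, separation by a plane, persists when the total mass is small compared with the gap. No symmetry, matter model, density bound or bound on the mass ratios is assumed, and black holes are allowed. This proves the static $n$-body conjecture of Beig and Schoen under this energy condition, with separation conditions that are stable under perturbation. The proof measures the force on a body with a Killing field transplanted from a reference geometry, in the manner of Chen, Wang and Yau.
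\end{abstract}

\maketitle

\section{Introduction}

In Newtonian gravity, two bodies on opposite sides of a plane cannot remain at rest, because each particle of one pulls each particle of the other toward the plane. The argument has no direct counterpart in general relativity. There is no force density, fields do not superpose, and a curved space has neither planes nor translations. Beig and Schoen \cite{BS} formulated the relativistic statement as the \emph{static $n$-body conjecture}: under a reasonable energy condition, there is no static configuration of $n\geq2$ suitably separated bodies. Finding the separation condition is part of the problem. Some condition is needed, since Andersson and Schmidt \cite{AS} constructed static systems of several elastic bodies. The conjecture also arises in the study of Bartnik's extension problem for disconnected boundaries \cite{AH}.

The known cases rest on special structure. Early partial results are due to M\"uller zum Hagen \cite{MzH}. Bunting and Masood-ul-Alam \cite{BM} excluded several black holes when there is no matter, and Cederbaum and Galloway \cite{CG} allowed additional bodies that are enclosed by photon spheres. For general matter, Beig and Schoen \cite{BS} proved the conjecture when a complete noncompact totally geodesic surface separates the bodies, as happens under a reflection symmetry. See \cite{BGS} for stationary versions. A generic metric contains no totally geodesic surface. To our knowledge, it was not known that two arbitrary bodies fail to be in equilibrium when they are simply far apart.

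We consider asymptotically flat static spacetimes $-V^2dt^2+g$ on $\R\times M$, where $\partial M$ is a possibly empty union of horizons. The energy condition is that the spacetime Ricci tensor is positive semidefinite. In terms of the density $\varrho$ and the principal pressures $p_i$, it reads
\begin{equation}\label{ec}
\varrho+p_1+p_2+p_3\geq0,\qquad \varrho+p_i-p_j-p_k\geq 0\quad(i,j,k\text{ distinct}).
\end{equation}
It holds for all matter with $|p_i|\le\varrho/3$, for fluids with $-\varrho/3\le p\le\varrho$, and for collisionless matter. We call such spacetimes \emph{static configurations} (Definition \ref{config}). Let $m$ be the ADM mass, and let $K\subset M$ be the union of the horizons and the support of the matter. Distances are measured with $g$.

\vskip 10pt
\noindent{\bf Theorem A} (Theorem \ref{far})
{\it For each $n$ there is a constant $\Lambda(n)$ with the following property. If the set $K$ of a static configuration is a union of $n$ sets of diameter at most $L$, then $\diam K\le\Lambda(n)L$.}
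\vskip 10pt

The $n$ sets need not be connected. Hence the case $n=2$ excludes two distant clusters of any number of stars and black holes, with a universal constant.

The next theorem is the relativistic form of Newton's argument. For a unit vector $e\in\R^3$, let $f_e$ be the time-independent solution of the wave equation that is asymptotic to $e\cdot x$ (Proposition \ref{coord}). Its level sets serve as planes.

\vskip 10pt
\noindent{\bf Theorem B} (Theorem \ref{slab})
{\it For each $\theta\in(0,1)$ there is $\eta>0$ with the following property. Suppose a static configuration satisfies $\diam K\le D$ and $m\le\eta D$. If $K$ does not meet a slab $\{|f_e-c|<\theta D\}$, then $K$ lies on one side of the slab.}
\vskip 10pt

Only the total mass is small here. The field inside a body may be arbitrarily strong. There is also a version that refers only to distances.

\vskip 10pt
\noindent{\bf Theorem C} (Theorem \ref{balls})
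{\it For each $\theta>0$ there is $\eta>0$ with the following property. Suppose the set $K$ of a static configuration is covered by two metric balls, each of which meets $K$. If their radii $r_1,r_2$ and the distance $d$ between their centers satisfy $d\geq(1+\theta)(r_1+r_2)$, then $m>\eta d$.}
\vskip 10pt

These results do not contain the theorem of \cite{BS}, which needs only nonnegative scalar curvature and no smallness. Condition \eqref{ec} is stronger than the strong energy condition, and the constants come from a compactness argument.

Our method follows an idea of Chen, Wang and Yau \cite{CWY}. To define conserved quantities without symmetry, they fit a reference geometry to a surface, carry the Killing fields of the reference back to the surface, and subtract the reference flux from the physical flux. We do this for the force on a body. Surface integrals for the force go back to Einstein, Infeld and Hoffmann \cite{EIH}. The difficulty is to control the error uniformly.

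For example, take a star of mass $m$ and a satellite of mass $\sigma$ at unit distance. The attraction has size $m\sigma$. With a flat reference, the nonlinear field of the star alone produces errors that do not decrease with $\sigma$, and these hide the attraction when $\sigma$ is very small. We therefore use a curved reference, fitted to the field on a sphere around the satellite. The main estimate, Proposition \ref{main}, shows that the physical field differs from this reference by an amount \emph{linear} in the mass of the satellite, whatever its interior may be.

Several tools are borrowed. The mass identity in Proposition \ref{coord} is a weighted form of Bartnik's identity for harmonic coordinates \cite{Ba}. Lemma \ref{isom} uses the argument of Cheeger and Colding \cite{CC}, which was applied to manifolds of small mass in \cite{KKL}. Comparison geometry was applied to static vacuum solutions by Anderson \cite{An} and Reiris \cite{Re}.

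\section{Definition of static configurations and harmonic coordinates}

The Ricci tensor of $-V^2dt^2+g$ has no mixed components. Its spatial part and its normal component are
\[P=\Ric(g)-V^{-1}\nabla^2V,\qquad q=V^{-1}\Delta V.\]

\begin{definition}\label{config}
A static configuration is a smooth, connected, complete Riemannian $3$-manifold $(M,g)$ with compact, possibly empty boundary, together with a smooth function $V$ that is positive in the interior, such that the following hold.
\begin{enumerate}
\item Outside a compact set, $P=0$, $q=0$, and $M$ is the exterior of a ball in $\R^3$ with
\[g=(1+2m/r)\delta+O(r^{-2}),\qquad V=1-m/r+O(r^{-2}).\]
These expansions may be differentiated.
\item The boundary consists of regular nondegenerate horizons. That is, $g$ extends smoothly by reflection to the double of $M$, $V$ extends to a smooth odd function, and $|\nabla V|$ is a positive constant on each component of $\partial M$.
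\item $P\geq0$ and $q\geq0$.
\end{enumerate}
We set $K=\partial M\cup\operatorname{supp}P\cup\operatorname{supp}q$.
\end{definition}

The expansion in (1) is the standard one for an asymptotically flat static vacuum end \cite{BM}. Condition (3) is \eqref{ec}. The maximum principle gives $V\le1$. Put
\[U=\log V,\qquad d\omega=V\,d\mathrm{vol}_g,\qquad \mathsf L=\Delta+\langle\nabla U,\nabla\,\cdot\,\rangle.\]
The operator $\mathsf L$ is the wave operator on time-independent functions, and it is symmetric with respect to $\omega$. Averages and $L^s$ norms on $M$ refer to $\omega$. Metric balls are written $\B_R(x)$.

The \emph{Komar measure}
\[\mu=\Delta V\,d\mathrm{vol}_g+|\nabla V|\,dA|_{\partial M}\]
is nonnegative, is supported in $K$, and has total mass $4\pi m$. We have $\mathsf LU=\mu$ in the sense that
\begin{equation}\label{komar}
\int\langle\nabla U,\nabla\phi\rangle\,d\omega=-\int\phi\,d\mu
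\end{equation}
for compactly supported Lipschitz functions $\phi$, which need not vanish on $\partial M$.

\begin{lemma}\label{comp}
There is a universal constant $C$ such that, for all balls,
\begin{align}
\omega(\B_R(x))&\le (R/s)^4\,\omega(\B_s(x))\qquad(s\le R),\label{doub}\\
\fint_{\B_R}\fint_{\B_R}\Big(\int_{[x,x']}\phi\Big)&\le CR\fint_{\B_{2R}}\phi\qquad(\phi\geq0),\label{seg}\\
\Big(\fint_{\B_R}|\phi-\phi_{\B_R}|^4\Big)^{1/4}&\le CR\Big(\fint_{\B_R}|\nabla\phi|^2\Big)^{1/2}.\label{sob}
\end{align}
Here $[x,x']$ is a shortest geodesic and $\phi_{\B_R}$ is the average of $\phi$.
\end{lemma}
\begin{proof}
A shortest curve between interior points is a geodesic of the double. It cannot touch the totally geodesic boundary. Let $J$ be the volume element in polar coordinates along such a geodesic. Since $P\geq0$,
\[(\log JV)''\le-\tfrac12\big((\log J)'\big)^2-\big((\log V)'\big)^2\le-\tfrac13\big((\log JV)'\big)^2.\]
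So $JV/s^3$ is nonincreasing in the arclength $s$. This gives \eqref{doub}. It is also the only input in the proof of the segment inequality \eqref{seg}, see \cite[Theorem 2.11]{CC}. The segment inequality implies a Poincar\'e inequality. On a geodesic space satisfying \eqref{doub}, this improves to \eqref{sob} by \cite{HK}.
\end{proof}

We use Anderson's estimate for static vacuum solutions \cite{An}. With $\rho=\dist(\cdot,K)$,
\begin{equation}\label{and}
|\nabla U|\le C\rho^{-1},\qquad|\mathrm{Rm}(g)|\le C\rho^{-2},
\end{equation}
where $C$ is universal. Pulling back by the exponential map and using elliptic regularity gives the corresponding scale-invariant bounds for all higher derivatives.

\begin{proposition}\label{coord}
There is a smooth proper map $f=(f^1,f^2,f^3):M\to\R^3$ with $\mathsf Lf=0$ and $f=x+O(r^{-1/2})$. Set $G^{ab}=\langle\nabla f^a,\nabla f^b\rangle$. Then
\begin{equation}\label{boch}
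\tfrac12\mathsf LG^{ab}=\nu^{ab}:=\langle\nabla^2f^a,\nabla^2f^b\rangle+P(\nabla f^a,\nabla f^b)+\langle\nabla U,\nabla f^a\rangle\langle\nabla U,\nabla f^b\rangle,
\end{equation}
and
\begin{equation}\label{total}
\int\nu^{ab}\,d\omega=4\pi m\,\delta^{ab},\qquad\int|\nabla V|^2d\omega\le4\pi m.
\end{equation}
The map $f$ is $1$-Lipschitz, and $|\nabla^{k+1}f|\le C_k\rho^{-k}$. If $K\neq\emptyset$, then $m>0$.
\end{proposition}
\begin{proof}
Since $V^2g=\delta+O(r^{-2})$, we have $\mathsf Lx^a=O(r^{-3})$. The Lax--Milgram theorem and the usual weighted estimates produce $f$, and its expansion may be differentiated. Near a horizon component, give $t$ the period $2\pi/|\nabla V|$. Then $g+V^2dt^2$ is a smooth metric on a disk bundle, and $\mathsf L$ is its Laplacian on invariant functions. Hence $f$ is smooth and even across $\partial M$, and $\langle\nabla U,\nabla f\rangle$ is smooth.

Equation \eqref{boch} is Bochner's formula, because $\Ric(g)-\nabla^2U=P+dU\otimes dU$. We have $G=(1-2m/r)I+O(r^{-3/2})$, and $V=0$ on $\partial M$. Integrating \eqref{boch} thus gives the first identity in \eqref{total}. Integrating $\dv(V\nabla V)\geq|\nabla V|^2$ gives the second statement.

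For a unit vector $e$, the function $G^{ab}e_ae_b$ is $\mathsf L$-subharmonic and tends to $1$. Therefore $G\le I$, so $f$ is $1$-Lipschitz. The higher bounds follow from \eqref{and}. Finally, $m=0$ forces $\mu=0$, $\nu=0$ and $G=I$, so that $K=\emptyset$.
\end{proof}

We write $f_e=e\cdot f$. Rigid motions of $\R^3$ may be applied to $f$ without affecting \eqref{boch} or \eqref{total}.

\begin{proposition}\label{massbound}
If $K$ is a union of $n$ sets of diameter at most $L$, then $m\le CnL$ for a universal constant $C$.
\end{proposition}
\begin{proof}
By \eqref{doub}, the set $\{L\le\rho\le2L\}$ is covered by $Cn$ balls of radius $L/2$ centered in it. By \eqref{and} and Bishop's inequality, each has volume at most $CL^3$. Apply \eqref{komar} to a cutoff function of $\rho$ that equals $1$ for $\rho\le L$ and $0$ for $\rho\geq2L$, and use $|\nabla U|\le C/L$.
\end{proof}

\section{Definition of quasi-local force}

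The conformal metric $\gamma=V^2g$ satisfies
\begin{equation}\label{conf}
\Ric(\gamma)=2\,dU\otimes dU+P-qg,\qquad\Delta_\gamma U=V^{-2}q.
\end{equation}
The stress of the gravitational potential is
\[T=2\,dU\otimes dU-|dU|^2_\gamma\,\gamma,\qquad \dv_\gamma T=2(\Delta_\gamma U)\,dU.\]
In vacuum, $T$ equals the Einstein tensor $\Ein(\gamma)$.

Fix a closed ball $B\subset\R^3$ and a closed concentric shell $\A\subset B$ with outer boundary $S=\partial B$. Let $y:\A\to\R^3$ be an embedding that is $C^4$-close to the inclusion. We use $y$ to transplant the flat metric and one of its Killing fields:
\[\delta_y=y^*\delta,\qquad X=\partial/\partial y^3.\]

\begin{definition}
The quasi-local force of a pair $(\gamma,U)$ on $\A$ with respect to $y$ is
\[F(\gamma,U)=\int_ST(X,\n)\,dA,\]
where the outward normal $\n$ and the area element are those of $\gamma$. We also set $Q(\gamma)=\int_S\Ein(\gamma)(X,\n)\,dA$.
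\end{definition}

Thus $F=Q$ in vacuum. The next lemma is the conservation law that makes $Q$ small when $y$ fits the geometry well.

\begin{lemma}\label{cons}
We have $Q(\delta_y)=0$. For metrics $\gamma,\gamma_0$ near $\delta$ in $C^2(\A)$,
\[|Q(\gamma)-Q(\gamma_0)|\le C\big(\|\gamma-\delta_y\|_{C^2}+\|\gamma_0-\delta_y\|_{C^2}\big)\|\gamma-\gamma_0\|_{C^2}.\]
\end{lemma}
\begin{proof}
The functional $Q$ is smooth, so it suffices to show that its derivative at $\delta_y$ vanishes. Extend $y$ to an embedding of $B$, and extend a given variation $k$ to $B$. At a flat metric, the linearized Einstein tensor $\Ein'(k)$ is divergence free. Since $X$ is Killing, so is the vector field dual to $\Ein'(k)(X,\cdot)$. Its flux through $S$ is therefore zero.
\end{proof}

The Newtonian counterpart of $F$ is the symmetric bilinear form
\[b(v,w)=\int_S\big(\partial_3v\,\partial_\n w+\partial_3w\,\partial_\n v-\langle dv,dw\rangle\,\n^3\big)\,dA,\]
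computed with $\delta$. Suppose $v$ is harmonic on $B$, and $\Delta w=\lambda$ is a measure with compact support in the interior of $B$. The divergence theorem gives
\begin{equation}\label{newt}
b(v,w)=\int\partial_3v\,d\lambda.
\end{equation}
We write $\mathsf N\lambda=-\frac1{4\pi|x|}*\lambda$ for the Newtonian potential. Moving $S$ to infinity shows that $b(\mathsf N\lambda,\mathsf N\lambda)=0$.

\section{Geometry of a configuration with small mass}

In this section $\diam K\le1$ and $K\neq\emptyset$. We fix $p\in K$ and write $\B_R=\B_R(p)$. We assume that $m$ is smaller than a universal constant.

\subsection{Integral estimates}

\begin{lemma}\label{vol}
For $R\geq1$ we have $C^{-1}R^3\le\omega(\B_R)\le CR^3$. Every locally Lipschitz function $\phi$ that tends to zero at infinity satisfies
\begin{equation}\label{gsob}
\Big(\fint_{\B_R}\phi^4\Big)^{1/4}\le CR^{-1/2}\|\nabla\phi\|_{L^2(M)}.
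\end{equation}
\end{lemma}
\begin{proof}
Put $\psi=|G-I|+1-V$. By \eqref{total}, $\|\nabla\psi\|^2_{L^2(M)}\le Cm$.

For $R\geq1$, choose $x$ with $d(x,p)=3R$. On $\B_R(x)$ we have $\rho\geq R$. Bishop's inequality and \eqref{doub} give $\omega(\B_R)\le C\omega(\B_{R/2}(x))\le CR^3$.

We claim that there are universal constants $\eta_0$ and $c_0\in(0,1)$ such that
\begin{equation}\label{impl}
\fint_{\B_{4R}}\psi\le\eta_0\quad\Longrightarrow\quad\omega(\B_R)\geq c_0R^3.
\end{equation}
Indeed, $|\nabla\psi|\le C/R$ on $\B_R(x)$. If $\eta_0$ is small, \eqref{doub} then forces $\psi\le1/10$ on $\B_{R/2}(x)$. There $f$ is a local diffeomorphism with $|df^{-1}|\le 2$. By lifting segments, its image contains a ball of radius $R/8$. Since $f$ is $1$-Lipschitz and $V\geq9/10$ there, $\omega(\B_{R/2}(x))\geq cR^3$. Now \eqref{doub} proves the claim.

Let $R_*$ be the least $R\geq1$ such that $\omega(\B_s)\geq c_0s^3$ for all $s\geq R$. It is finite because $\omega(\B_s)/s^3\to4\pi/3$. For $s\geq R_*$, \eqref{sob} gives
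\[|\phi_{\B_s}-\phi_{\B_{2s}}|\le Cs^{-1/2}\|\nabla\phi\|_{L^2(M)}.\]
Summing over dyadic radii and using \eqref{sob} again proves \eqref{gsob} for $R\geq R_*$. In particular, $\fint_{\B_s}\psi\le Cm^{1/2}\le\eta_0$ for $s\geq R_*$. By \eqref{impl}, $R_*\le\max(1,R_*/4)$. Hence $R_*=1$.
\end{proof}

Let $\phi_k=\max(-k,\min(\phi,k))$. The following is the truncation argument for equations with measure data \cite{BG}.

\begin{lemma}\label{trunc}
Suppose that $\phi$ tends to zero at infinity, and that for all $k>0$ the function $\phi_k$ is locally Lipschitz with $\int|\nabla\phi_k|^2d\omega\le k\lambda$. Then, for $R\geq1$,
\[\Big(\fint_{\B_R}|\phi|^{3/2}\Big)^{2/3}+R\fint_{\B_R}|\nabla\phi|\le\frac{C\lambda}R.\]
\end{lemma}
\begin{proof}
By \eqref{gsob}, the fraction of $\B_R$ on which $|\phi|\geq k$ is at most $C(\lambda/kR)^2$. Hence the fraction on which $|\nabla\phi|>s$ is at most $C(\lambda/kR)^2+Ck\lambda s^{-2}R^{-3}$. For $k^3=\lambda s^2R$, this is $C(\lambda/sR^2)^{4/3}$. Integrate the two distribution functions.
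\end{proof}

Testing the equation with $\phi_k$ verifies the hypothesis whenever $\mathsf L\phi$ is a measure of total variation at most $\lambda$. By \eqref{komar}, \eqref{boch} and \eqref{total},
\begin{equation}\label{lin}
\Big(\fint_{\B_R}\big(|U|+|G-I|\big)^{3/2}\Big)^{2/3}\le\frac{Cm}R\qquad(R\geq1).
\end{equation}

\begin{lemma}\label{isom}
For $R\geq1$ and $x,x'\in\B_R$,
\[0\le d(x,x')-|f(x)-f(x')|\le Cm^{1/18}R.\]
In particular, $|f(x)-f(p)|\geq\frac12d(x,p)$ when $d(x,p)\geq1$.
\end{lemma}
\begin{proof}
Along a shortest unit speed geodesic, the velocity of the image under $f$ has oscillation at most $\int|\nabla^2f|$. Its length is at least $1-|G-I|$. Therefore
\[d(x,x')-|f(x)-f(x')|\le\int_{[x,x']}\big(2R|\nabla^2f|+|G-I|\big).\]
By \eqref{seg}, \eqref{total} and \eqref{lin}, the left side has average at most $Cm^{1/2}R$ on $\B_R\times\B_R$. It is nonnegative and Lipschitz. If it equals $sR$ at some pair, then \eqref{doub} shows that its average is at least $cs^9R$.
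\end{proof}

\subsection{The Newtonian limit}\label{setting}

Fix $\theta\in(0,1)$. Consider a sequence of static configurations such that $\diam K\le1$, $\varepsilon:=m\to0$, and
\[K=K_+\cup K_-,\qquad K_\pm\neq\emptyset,\qquad\pm f^3\geq\theta\text{ on }K_\pm.\]
We suppress the index and pass to subsequences freely. Constants may now depend on $\theta$. Convergence and estimates on Euclidean domains hold in $C^k$ for every $k$, unless stated otherwise.

After a horizontal translation, $f(K)$ lies in $\{(x^1)^2+(x^2)^2\le1,\ |x^3|\le1\}$. Put $\ell=2/\theta$ and $z_\pm=(0,0,\pm\ell)$. Then $f(K_\pm)\subset\{|x-z_\pm|\le\ell-\theta/2\}$. Define
\begin{gather*}
W=\{|x-z_+|>\ell-\theta/3\}\cap\{|x-z_-|>\ell-\theta/3\},\\
B=\{|x-z_+|\le\ell\},\qquad\A=\{\ell-\theta/4\le|x-z_+|\le\ell\}\subset W.
\end{gather*}
The measures $\varepsilon^{-1}f_*\mu$ converge to a measure $\mu_++\mu_-$ of total mass $4\pi$, where $\mu_\pm$ is supported in $\{\pm x^3\geq\theta\}$. After a reflection, we may assume $\mu_-\neq0$. Put $v_\pm=\mathsf N\mu_\pm$. Then $v_-$ is harmonic on $B$, and
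\begin{equation}\label{pull}
\partial_3v_->0\quad\text{on }\{x^3\geq0\}.
\end{equation}

In a region of vacuum where $f$ is a chart, we have $\mathsf L=G^{cd}\partial_c\partial_d$ and $\nabla^2f^a=-\Gamma^a$, where $\Gamma$ denotes the Christoffel symbols of $g=G^{-1}$. So \eqref{komar} and \eqref{boch} become the \emph{reduced equations}
\begin{equation}\label{red}
\begin{split}
G^{cd}\partial_c\partial_dG^{ab}&=2G^{ce}G^{dl}\,\Gamma^a_{cd}\Gamma^b_{el}+2G^{ac}G^{bd}\partial_cU\partial_dU,\\
G^{cd}\partial_c\partial_dU&=0.
\end{split}
\end{equation}

\begin{proposition}\label{limit}
For small $\varepsilon$, the map $f:f^{-1}(W)\to W$ is a diffeomorphism. In this chart, $(G-I,U)=O(\varepsilon)$ and $U/\varepsilon\to v_++v_-$ on compact subsets of $W$.
\end{proposition}
\begin{proof}
Let $x\in f^{-1}(W)$ and $R=\max(1,d(x,p))$. As $f$ is $1$-Lipschitz, $\rho(x)\geq\theta/6$, and hence $\rho(x)\geq\theta R/12$. Thus $|\nabla G|+|\nabla U|\le C/R$ on $\B_{\theta R/24}(x)$. By \eqref{lin} and \eqref{doub}, $G\to I$ and $U\to0$ uniformly on $f^{-1}(W)$. So $f$ is a proper local diffeomorphism over the connected set $W$, and hence a covering. It has one sheet near infinity.

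On compact subsets of $W$, all derivatives of $(G,U)$ are bounded. We may thus view \eqref{red} as a homogeneous linear elliptic system for $(G-I,U)$ with bounded coefficients. Then \eqref{lin} gives $(G-I,U)=O(\varepsilon)$.

For $\phi\in C^\infty_c(\R^3)$, we have $\mathsf L(\phi\circ f)=G^{ab}(\partial_a\partial_b\phi)\circ f$. Therefore
\[\int U\,(\Delta\phi)\circ f\,d\omega=\int\phi\circ f\,d\mu+O\big(\|U\|_{L^{3/2}}\|G-I\|_{L^3}\big).\]
By Lemma \ref{isom}, the norms can be taken over a ball of fixed radius. Since $G$ is bounded, \eqref{lin} shows that the error is $o(\varepsilon)$. Hence $\varepsilon^{-1}f_*(U\omega)$ converges to a solution $v$ of $\Delta v=\mu_++\mu_-$. By \eqref{lin}, the average of $|v|$ on a large ball of radius $R$ is $O(R^{-1})$. So $v=v_++v_-$. Finally, $f_*\omega$ converges to Lebesgue measure on $W$.
\end{proof}

The limit $\mu_+$ may be zero, although $K_+$ is not empty. The next section deals with this possibility.

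\section{Comparison with the reference geometry}

We remain in the setting of \S\ref{setting}. Put $\Omega=f^{-1}(B)$. It contains $K_+$, misses $K_-$, and lies in a ball $\B_R$ of fixed radius.

\begin{definition}
The reference geometry of $\Omega$ is the small solution $(G_0,U_0)$ of \eqref{red} on $B$ that equals $(G,U)$ on $S$. We set $g_0=G_0^{-1}$ and $\gamma_0=e^{2U_0}g_0$.
\end{definition}

The linearization of \eqref{red} at $(I,0)$ is the Laplacian. So the reference exists by the implicit function theorem, and $(G_0-I,U_0)=O(\varepsilon)$ on $B$. It need not be exactly vacuum. Its defect is governed by the vector field
\begin{equation}\label{gauge}
Z^a=\partial_bG_0^{ab}+G_0^{ab}\partial_b\big(U_0-\tfrac12\log\det G_0\big),
\end{equation}
as we show in Lemma \ref{app}. The same expression formed from $(G,U)$ is $\mathsf Lf^a$, which vanishes.

We transplant the reference to $\Omega$ by $f$, which need not be injective there. Define
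\begin{gather*}
h=G-G_0\circ f,\qquad u=U-U_0\circ f,\qquad\Xi^a=\nabla^2f^a+\big((\Gamma_0)^a_{cd}\circ f\big)\,df^c\otimes df^d,\\
\tau^{ab}=\langle\Xi^a,\Xi^b\rangle+P(\nabla f^a,\nabla f^b)+\langle\nabla u,\nabla f^a\rangle\langle\nabla u,\nabla f^b\rangle.
\end{gather*}
The matrix $\tau$ is positive semidefinite. We measure the content of $\Omega$ by
\[\sigma=\mu(\Omega)+\int_\Omega\tr\tau\,d\omega.\]
Since $\tr\tau\le2\tr\nu+C\varepsilon^2$, we have $\sigma\le C\varepsilon$.

\begin{proposition}\label{main}
For small $\varepsilon$ we have $\sigma>0$, and the following hold.
\begin{enumerate}
\item $(h,u)=O(\sigma)$ on $\A$, and $Z=O(\sigma)$ on $B$.
\item The measures $\sigma^{-1}f_*(\mu|_\Omega)$ converge to a measure $\dot\mu$ of total mass $1/4$, supported in $(B\setminus\A)\cap\{x^3\geq\theta\}$.
\item On $\A$, $u/\sigma$ converges to the solution $\dot u$ of $\Delta\dot u=\dot\mu$ in $B$ with $\dot u|_S=0$.
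\end{enumerate}
\end{proposition}

We first prove an estimate that holds throughout the body.

\begin{lemma}\label{core}
On $\Omega$,
\begin{equation}\label{diff}
\mathsf Lh=2\tau+O\big(\varepsilon(|h|+|\Xi|+|\nabla u|)\big),\qquad\mathsf Lu=\mu+O(\varepsilon|h|),
\end{equation}
and
\[\|h\|_{L^{3/2}(\Omega)}+\|u\|_{L^{3/2}(\Omega)}+\|\Xi\|_{L^1(\Omega)}+\|\nabla u\|_{L^1(\Omega)}\le C\sigma.\]
\end{lemma}
\begin{proof}
We omit compositions with $f$. Recall that $|df|$ is bounded. If $w$ is a component of $(G_0,U_0)$, then
\[\mathsf Lw=G^{cd}\partial_c\partial_dw=G_0^{cd}\partial_c\partial_dw+O(\varepsilon|h|).\]
Substituting the definitions of $\Xi$ and $u$ into \eqref{boch} gives
\begin{align*}
\nu^{ab}={}&\tau^{ab}+G_0^{ce}G_0^{dl}(\Gamma_0)^a_{cd}(\Gamma_0)^b_{el}+G_0^{ac}G_0^{bd}\partial_cU_0\partial_dU_0\\
&+O\big(\varepsilon|\Xi|+\varepsilon|\nabla u|+\varepsilon^2|h|\big).
\end{align*}
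Subtracting \eqref{red} for the reference proves \eqref{diff}.

Let $\mathcal E=\int_\Omega(|h|+|\Xi|+|\nabla u|)\,d\omega$. This is finite even in the presence of horizons, because $|\nabla U|\,d\omega=|\nabla V|\,d\mathrm{vol}_g$. Both $h$ and $u$ vanish on $f^{-1}(S)$. Extend them by zero, test \eqref{diff} with their truncations, and apply Lemma \ref{trunc}. We obtain
\begin{equation}\label{step}
\|h\|_{L^{3/2}}+\|u\|_{L^{3/2}}+\|\nabla h\|_{L^1}+\|\nabla u\|_{L^1}\le C(\sigma+\varepsilon\mathcal E).
\end{equation}

It remains to estimate $\Xi$. Where $|h|\le1/10$, the map $f$ is a local chart and $\Xi=\Gamma_0-\Gamma$. So $|\Xi|\le C(|\nabla h|+\varepsilon|h|)$ there. On the remaining set, the inequalities of Cauchy--Schwarz and Chebyshev give
\[\int_{\{|h|>1/10\}}|\Xi|\,d\omega\le\sigma^{1/2}\big(10\|h\|_{L^1}\big)^{1/2}\le C\big(\sigma+\|h\|_{L^1}\big).\]
Together with \eqref{step}, this yields $\mathcal E\le C(\sigma+\varepsilon\mathcal E)$. Hence $\mathcal E\le C\sigma$ for small $\varepsilon$, and the lemma follows.
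\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Suppose $\sigma=0$. Then $\mu(\Omega)=0$, so $\Omega$ contains no horizon and $q=0$ there. By Lemma \ref{core}, $h=0$, so $df$ is invertible. Then $\tau=0$ forces $P=0$ on $\Omega$. This contradicts $K_+\neq\emptyset$.

On $B\cap W$, both $(G,U)$ and $(G_0,U_0)$ solve \eqref{red}. Their difference solves a homogeneous linear elliptic system, vanishes on $S$, and has $L^1$ norm $O(\sigma)$. Schauder estimates give $(h,u)=O(\sigma)$ on $\A$. Subtracting the identity $\mathsf Lf=0$ from \eqref{gauge}, we get
\begin{equation}\label{Zlin}
Z^a=-\partial_b\big(h^{ab}+(u-\tfrac12\tr h)\delta^{ab}\big)+O(\varepsilon\sigma)\quad\text{on }\A.
\end{equation}
By Lemma \ref{app}, $Z$ solves on $B$ a homogeneous linear system whose coefficients differ from those of the Laplacian by $O(\varepsilon)$. Its boundary values are $O(\sigma)$. Hence $Z=O(\sigma)$ on $B$, and $Z/\sigma$ converges to a harmonic vector field. This proves (1).

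Let $\dot\mu$ and $\dot\tau$ be the limits of $\sigma^{-1}f_*(\mu|_\Omega)$ and $\sigma^{-1}f_*(\tau\omega|_\Omega)$. The support of $\dot\mu$ is as stated, because $\mu|_\Omega$ is supported in $K_+$. On $\A$ we have $\tau=O(\sigma^2)$, so $\dot\tau$ is supported in the closure of $B\setminus\A$. By the definition of $\sigma$,
\begin{equation}\label{one}
\dot\mu(B)+\tr\dot\tau(B)=1.
\end{equation}

Let $(\dot h,\dot u)$ be the limit of $(h,u)/\sigma$ on $\A$. Given a smooth $\chi$ supported in the interior of $\A$, solve $\Delta\phi=\chi$ in $B$ with $\phi|_S=0$. We test \eqref{diff} with $\phi\circ f$ and integrate by parts twice. There are no boundary terms: both factors vanish on $f^{-1}(S)$, and $V\log V$ tends to zero at the horizons. By Lemma \ref{core},
\[\int_\Omega u\,(\chi\circ f)\,d\omega=\int_\Omega\phi\circ f\,d\mu+O\big(\varepsilon\sigma+\sigma\|G-I\|_{L^3(\Omega)}\big).\]
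The error is $o(\sigma)$, so $\int\dot u\chi\,dx=\int\phi\,d\dot\mu$. This proves (3). In the same way, $\dot h$ agrees on $\A$ with the solution of $\Delta\dot h=2\dot\tau$ that vanishes on $S$.

Finally, we compute $\dot\mu(B)$. The argument is a form of von Laue's theorem that the total stress of a static body vanishes. Put
\[s^{ab}=2\dot\tau^{ab}+(\dot\mu-\tr\dot\tau)\delta^{ab}.\]
On $\A$, the field $\dot h^{ab}+(\dot u-\frac12\tr\dot h)\delta^{ab}$ differs from $\mathsf Ns^{ab}$ by a function that is harmonic on $B$. By \eqref{Zlin}, $\partial_b\mathsf Ns^{ab}$ therefore agrees on the interior of $\A$ with a function harmonic on $B$. It is also harmonic outside the support of $s$, and it decays at infinity. By Liouville's theorem, it vanishes outside $B$. Its leading term at infinity is $s^{ab}(B)x^b/(4\pi|x|^3)$, so $s^{ab}(B)=0$. Taking the trace gives $\tr\dot\tau(B)=3\dot\mu(B)$. By \eqref{one}, $\dot\mu(B)=1/4$.
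\end{proof}

\section{Non-existence of separated bodies}

\begin{theorem}\label{slab}
For each $\theta\in(0,1)$ there is $\eta>0$ such that, in a static configuration with $\diam K\le D$ and $m\le\eta D$, no slab $\{|f_e-c|<\theta D\}$ disjoint from $K$ has points of $K$ on both sides.
\end{theorem}
\begin{proof}
Suppose not. After scaling and a rigid motion of $f$, we obtain a sequence as in \S\ref{setting}.

We use the following fact. If $k$ is a symmetric tensor on $\A$ or on $B$ whose linearized Ricci tensor at $\delta$ vanishes, then $k=\Lie_Y\delta$ for some vector field $Y$. Indeed, in dimension three the linearized curvature tensor vanishes too, and both domains are simply connected. The embedding $y=x+\varepsilon Y$ then satisfies $\delta_y=\delta+\varepsilon k+O(\varepsilon^2)$.

\medskip
\noindent\emph{Case 1: $\mu_+\neq0$.} Let $k$ be the limit of $(\gamma-\delta)/\varepsilon$ on $\A$. By \eqref{conf}, $\Ric(\gamma)=O(\varepsilon^2)$ there. So we can choose $y$ with $\gamma-\delta_y=o(\varepsilon)$. Lemma \ref{cons}, applied to $\gamma$ and $\delta_y$, gives
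\[F(\gamma,U)=Q(\gamma)=o(\varepsilon^2).\]
On the other hand, by Proposition \ref{limit} and \eqref{newt},
\[\varepsilon^{-2}F(\gamma,U)\longrightarrow b(v_++v_-,v_++v_-)=2\int\partial_3v_-\,d\mu_+.\]
This is positive by \eqref{pull}, a contradiction.

\medskip
\noindent\emph{Case 2: $\mu_+=0$.} Then $\mu(\Omega)=o(\varepsilon)$. By Proposition \ref{main}(2), $\sigma=o(\varepsilon)$. Let $P_0,q_0,T_0$ be the quantities formed from the reference. By Lemma \ref{app} and Proposition \ref{main}(1), on $B$,
\[P_0=O(\sigma),\qquad q_0=O(\varepsilon\sigma).\]
By \eqref{conf}, $\Ric(\gamma_0)=o(\varepsilon)$ on $B$. So we can choose $y$, now defined on all of $B$, with $\gamma_0-\delta_y=o(\varepsilon)$. On $\A$ we have $\gamma-\gamma_0=O(\sigma)$, so also $\gamma-\delta_y=o(\varepsilon)$. Lemma \ref{cons} gives
\begin{equation}\label{QQ}
Q(\gamma)-Q(\gamma_0)=o(\varepsilon\sigma).
\end{equation}

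Next consider $E=\Ein(\gamma_0)-T_0$. By \eqref{conf}, $E=O(\sigma)$. The Bianchi identity gives
\[\dv_{\gamma_0}E=-2e^{-2U_0}q_0\,dU_0=O(\varepsilon^2\sigma).\]
Since $X$ is parallel for $\delta_y$, we have $\nabla^{\gamma_0}X=o(\varepsilon)$. The divergence theorem on $(B,\gamma_0)$ yields
\[Q(\gamma_0)-F(\gamma_0,U_0)=\int_B\Big((\dv_{\gamma_0}E)(X)+\langle E,\nabla^{\gamma_0}X\rangle\Big)=o(\varepsilon\sigma).\]
Combining this with \eqref{QQ} and $F(\gamma,U)=Q(\gamma)$, we obtain
\begin{equation}\label{balance}
F(\gamma,U)-F(\gamma_0,U_0)=o(\varepsilon\sigma).
\end{equation}

We now evaluate the left side directly. The functional $F$ is quadratic in $dU$. Replacing $\gamma$ by $\gamma_0$ changes it by $O(\varepsilon^2\sigma)$, and the term quadratic in $du$ is $O(\sigma^2)=o(\varepsilon\sigma)$. On $\A$ we have $U_0/\varepsilon\to v_-$ and $u/\sigma\to\dot u$. By \eqref{newt},
\[\frac{F(\gamma,U)-F(\gamma_0,U_0)}{\varepsilon\sigma}\longrightarrow2\,b(v_-,\dot u)=2\int\partial_3v_-\,d\dot\mu.\]
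This is positive by \eqref{pull} and Proposition \ref{main}(2), which contradicts \eqref{balance}.
\end{proof}

\begin{theorem}\label{far}
For each $n$ there is $\Lambda(n)$ such that, if the set $K$ of a static configuration is a union of $n$ sets of diameter at most $L$, then $\diam K\le\Lambda(n)L$.
\end{theorem}
\begin{proof}
We may assume $n\geq2$ and $\diam K=1$. We derive a contradiction when $L$ is sufficiently small in terms of $n$. By Proposition \ref{massbound}, $m\le CnL$. By Lemma \ref{isom}, $f(K)$ has diameter at least $1/2$. Hence so does $f_e(K)\subset\R$ for some unit vector $e$.

The set $f_e(K)$ is covered by $n$ intervals of length $L$. If $L\le1/(4n)$, it has a gap of length at least $1/(4n)$ with points on both sides. Once $CnL\le\eta$, this contradicts Theorem \ref{slab} with $D=1$ and $\theta=1/(8n)$.
\end{proof}

\begin{theorem}\label{balls}
For each $\theta>0$ there is $\eta>0$ with the following property. Suppose that $K\subset\B_{r_1}(p_1)\cup\B_{r_2}(p_2)$, that both balls meet $K$, and that $d:=d(p_1,p_2)\geq(1+\theta)(r_1+r_2)$. Then $m>\eta d$.
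\end{theorem}
\begin{proof}
Scale so that $d=1/2$. Then $\diam K\le1$, and $p_1,p_2$ lie within distance $1$ of any $p\in K$. The map $f$ sends the two balls into Euclidean balls of the same radii. If $m$ is small, Lemma \ref{isom} shows that the gap between these is at least
\[\frac{\theta}{2(1+\theta)}-Cm^{1/18}\geq\frac{\theta}{4(1+\theta)}.\]
For sufficiently small $m$, this contradicts Theorem \ref{slab}.
\end{proof}

\section{Conclusion}

Static configurations that satisfy \eqref{ec} have the following properties.

1. The distances between $n$ bodies are bounded by a constant $\Lambda(n)$ times the largest diameter of a body.

2. When the total mass is small compared with the gap, two groups of bodies cannot be separated by a plane or lie in disjoint metric balls.

3. These statements are uniform in the masses and in the internal structure of the bodies, and they include black holes.

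We have not treated rotating bodies, weaker energy conditions, or separation by a plane when the total mass is comparable to the gap.

\appendix
\section{The reduced equations}

\begin{lemma}\label{app}
Let $(G,U)$ be a smooth solution of \eqref{red} on a domain in $\R^3$. Put $g=G^{-1}$, $V=e^U$ and $Z^a=\mathsf Lx^a$, so that $Z$ is given by the expression in \eqref{gauge}. Then
\[P=-\tfrac12\Lie_Zg,\qquad q=Z(U).\]
Moreover, $Z$ solves a system
\[G^{cd}\partial_c\partial_dZ^a+\alpha^{ac}_b\partial_cZ^b+\beta^a_bZ^b=0,\]
where $\alpha$ and $\beta$ are smooth functions of the $2$-jet of $(G,U)$ that vanish at the flat solution.
\end{lemma}
\begin{proof}
For any function $\phi$, we have $\mathsf L\phi=G^{cd}\partial_c\partial_d\phi+Z(\phi)$. Hence $q=\mathsf LU=Z(U)$. Bochner's formula for the coordinate functions reads
\begin{align*}
\mathsf LG^{ab}={}&2\langle\nabla^2x^a,\nabla^2x^b\rangle+2(P+dU\otimes dU)(\nabla x^a,\nabla x^b)\\
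&+G^{ac}\partial_cZ^b+G^{bc}\partial_cZ^a.
\end{align*}
Subtracting the first equation in \eqref{red} leaves
\[2P^{ab}=Z(G^{ab})-G^{ac}\partial_cZ^b-G^{bc}\partial_cZ^a=-(\Lie_Zg)^{ab}.\]
Together, the two identities say that $\mathbf g=-V^2dt^2+g$ satisfies $\Ric(\mathbf g)=-\frac12\Lie_Z\mathbf g$. The contracted Bianchi identity then gives $\Box_{\mathbf g}Z+\Ric(\mathbf g)(Z)=0$. Since $Z$ is independent of $t$, this is the stated system.
\end{proof}

\end{document}
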